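\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,url}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{ppec}{Prime Pair Error Conjecture}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Prime pairs beyond the Hardy--Littlewood bound]{The mean square error in counting prime pairs:\\ beyond the Hardy--Littlewood bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Generalized Riemann Hypothesis, we lower the Hardy--Littlewood exponent for the total squared error in the prime pair and Goldbach formulas from $5/2$ to $19/8$, and the exponent for the error in the three primes formula from $7/4$ to $27/16$.
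\end{abstract}

\maketitle

\section{Introduction}

For an integer $N\geq2$ write
\[
S(\alpha)=\sum_{n\leq N}\Lambda(n)e(n\alpha),\qquad
\psi_2(N,k)=\sum_{\substack{n,n'\leq N\\ n'-n=k}}\Lambda(n)\Lambda(n'),
\]
with $\Lambda$ the von Mangoldt function and $e(u)=e^{2\pi iu}$. The numbers $\psi_2(N,k)$ count prime pairs, and they are the Fourier coefficients of $|S|^2$. For $k\neq0$, Hardy and Littlewood \cite{HL3} predicted that $\psi_2(N,k)$ is close to $\fS(k)(N-|k|)$, where
\[
\fS(k)=\sum_{q=1}^{\infty}\frac{\mu(q)^2}{\phi(q)^2}c_q(k)
\]
and $c_q$ is Ramanujan's sum. Chou, Haag, Huryn and Ledoan \cite{CHHL} measured the accuracy of this prediction by
\[
E(N)=\sum_{1\leq|k|\leq N}\bigl(\psi_2(N,k)-\fS(k)(N-|k|)\bigr)^2,
\]
and made the following conjecture.

\begin{ppec}
The ratio $E(N)/(N\log N)^2$ tends to a positive limit.
\end{ppec}

They proved that $E(N)=\Omega(N^{1+2\Theta-\epsilon})$, where $\Theta$ is the supremum of the real parts of the zeros of $\zeta(s)$. A strong upper bound therefore requires information about zeros. Under the Generalized Riemann Hypothesis for Dirichlet $L$-functions (GRH), the upper bound recorded in \cite{CHHL} is
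\begin{equation}\label{old}
E(N)\ll N^{5/2}(\log N)^{O(1)}.
\end{equation}

The exponent $5/2$ goes back to the 1924 paper of Hardy and Littlewood \cite{HL5} on Goldbach's problem; see Goldston \cite{Go} for a version with logarithms. We have not found a smaller exponent in the literature. It results from two facts: GRH gives $S(\alpha)\ll N^{3/4+\epsilon}$ on the minor arcs, and $\int_0^1|S|^2\ll N\log N$. These facts allow $|S|$ to have size $N^{3/4}$ on a subset of the minor arcs of measure $N^{-1/2}$. We show that such large values are much rarer than this.

\begin{theorem}\label{t1}
Assume GRH. For every $\epsilon>0$,
\[
E(N)\ll N^{19/8+\epsilon}.
\]
\end{theorem}

This does not prove the conjecture. It removes a quarter of the gap between the exponent in \eqref{old} and the conjectured exponent $2$. In particular, the error in the prime pair formula is $O(N^{11/16+\epsilon})$ for almost all $k\leq N$, where \eqref{old} gives $O(N^{3/4+\epsilon})$.

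A proof of GRH was announced by Alp\"oge \cite{Al} in November 2026; see \cite[Section 1]{So} for an account. We have not examined it, and we keep GRH as a hypothesis. Two other recent papers are close to our subject. Li and Liu \cite{LL} use a fourth moment estimate on the minor arcs to obtain square root bounds for the exceptional sets in the Goldbach and prime difference problems from a zero-free half-plane. Maynard, Pandey and Radziwi\l\l{} \cite{MPR} lower the exponent $4/5$ in Vinogradov's unconditional pointwise bound for $S(\alpha)$ to $19/24$.

\section{Statement of results}

Let $\T=\mathbb{R}/\Z$, and let $\|x\|$ be the distance from $x$ to $\Z$. For $\cA\subseteq\T$ we write $|\cA|$ for its measure and $p^{-1}\cA=\{\alpha\in\T:p\alpha\in\cA\}$. The notation $n\sim X$ means $X/2<n\leq X$. The number $\epsilon>0$ is arbitrary and may change from line to line. Implied constants may depend on $\epsilon$ and on the implied constants in the hypotheses. Put
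\[
\cB(h,\delta)=\{\alpha\in\T:\|h\alpha\|\leq\delta\},\qquad
\fM(X,Y)=\bigcup_{1\leq h\leq Y}\cB(h,Y/X).
\]
Thus $\fM(X,Y)$ is the union of the arcs $|\alpha-a/q|\leq Y/(qX)$ with $q\leq Y$ and $(a,q)=1$. Our major arcs are $\fM=\fM(N,N^{1/3})$, and $\fm=\T\setminus\fM$.

Theorem \ref{t1} comes from a fourth moment estimate.

\begin{theorem}\label{t2}
Assume GRH, and let $f$ be $\Lambda$ or $\mu$. Then
\[
\int_{\fm}\Bigl|\sum_{n\leq N}f(n)e(n\alpha)\Bigr|^4d\alpha\ll N^{19/8+\epsilon}.
\]
\end{theorem}

The same estimate applies to sums of primes. Let
\[
R_s(n)=\sum_{n_1+\dots+n_s=n}\Lambda(n_1)\cdots\Lambda(n_s).
\]

\begin{corollary}\label{c1}
Assume GRH. Then
\[
\sum_{n\leq N}\bigl(R_2(n)-\fS(n)n\bigr)^2\ll N^{19/8+\epsilon}.
\]
\end{corollary}

\begin{corollary}\label{c2}
Assume GRH. Then
\[
R_3(N)=\frac{N^2}{2}\sum_{q=1}^\infty\frac{\mu(q)}{\phi(q)^3}c_q(N)+O(N^{27/16+\epsilon}).
\]
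\end{corollary}

The classical exponent in Corollary \ref{c2} is $7/4$; see \cite{HL3,FG}. In the next result, the pointwise bound of Baker and Harman \cite{BH} gives the exponent $5/2$.

\begin{corollary}\label{c3}
Assume GRH. Then
\[
\sum_{1\leq k<N}\Bigl(\sum_{n\leq N-k}\mu(n)\mu(n+k)\Bigr)^2\ll N^{19/8+\epsilon}.
\]
\end{corollary}

In the proof of Theorem \ref{t2}, GRH serves only to show that a set of large values avoids wide major arcs and is thin in every set $\cB(h,\delta)$. The rest of the argument is unconditional. Let $X$ be large, and let
\[
X^{3/8}\leq Y\leq X^{1/2},\qquad \sigma=X^{3/8}Y^{-2}.
\]
We call $\cE\subseteq\T$ \emph{$(X,Y)$-diffuse} if it is a union of at most $X^2$ intervals, has measure $\sigma$, is disjoint from $\fM(X,Y)$, and satisfies
\begin{equation}\label{diffuse}
|\cE\cap\cB(h,\delta)|\leq\delta/Y\qquad(1\leq h\leq X,\ \delta>0).
\end{equation}

\begin{theorem}\label{t3}
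If $\cE$ is $(X,Y)$-diffuse and $f$ is $\Lambda$ or $\mu$, then
\[
\frac1\sigma\int_{\cE}\Bigl|\sum_{n\sim X}f(n)e(n\alpha)\Bigr|\,d\alpha\ll X^\epsilon(XY)^{1/2}.
\]
\end{theorem}

Parseval's identity would give $X^\epsilon(X/\sigma)^{1/2}$, which is larger by the factor $(Y/X^{3/8})^{1/2}$.

For bilinear sums with a variable between $X^{1/4}$ and $X^{3/8}$, we prove this bound by counting relations $k\alpha\approx k'\alpha'$ between points of $\cE$. The geometry of numbers places any two related points in a common set $\cB(h,\delta)$, where \eqref{diffuse} applies. This argument misses products of five primes of size about $X^{1/5}$. For these we prove that multiplication by primes expands a diffuse set.

\begin{theorem}\label{t4}
Let $\cE$ be $(X,Y)$-diffuse. Suppose that $1\leq K\leq P$ and $P^4K\ll X$. Let $M\ll X/P$ be a positive integer, and let $\cF\subseteq\T$ be a union of intervals $[j/M,(j+1)/M)$. Then, with $p$ running over primes,
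\[
\frac1\sigma\sum_{p\sim P}|\cE\cap p^{-1}\cF|\ll\frac YK+(PY|\cF|)^{1/2}.
\]
\end{theorem}

Several ideas in the proofs come from earlier work. The passage from large values to pairs of points is in the manner of Hal\'asz and Montgomery \cite{Mo}. Approximate affine relations among large values also play a central part in the work of Guth and Maynard \cite{GM} on Dirichlet polynomials. Counting paths in a graph of relations $p\alpha\approx p'\alpha'$, and lifting two related frequencies to a common one, are devices from the study of Fourier uniformity by Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT} and by Walsh \cite{Wa}. Bilinear structure is combined with mean square estimates near rationals in \cite{PR,KLSW}, for the purpose of bounding $L^1$ norms from below.

\section{Proof of Theorem \ref{t1} and the corollaries}

In this section we take Theorem \ref{t2} for granted. Put $\vartheta=1$ if $f=\Lambda$ and $\vartheta=0$ if $f=\mu$. We use the following classical consequence of GRH (see \cite{BH}). For $x,q\leq N$, $(a,q)=1$ and $|\beta|\leq1/2$,
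\begin{equation}\label{pointwise}
\sum_{n\leq x}f(n)e\Bigl(\frac{an}{q}+n\beta\Bigr)
=\vartheta\frac{\mu(q)}{\phi(q)}\sum_{n\leq x}e(n\beta)
+O\bigl(N^\epsilon(xq)^{1/2}(1+x|\beta|)^{1/2}\bigr).
\end{equation}

Let $N$ be large, so that the arcs of $\fM$ are disjoint, and let $I(\beta)=\sum_{n\leq N}e(n\beta)$. Define $S_0(\alpha)=\mu(q)I(\alpha-a/q)/\phi(q)$ on the arc about $a/q$, and $S_0=0$ on $\fm$. Then $\int_\T(|S|^2+|S_0|^2)\ll N\log N$, and \eqref{pointwise} gives $S-S_0\ll N^{2/3+\epsilon}$ on $\fM$. By Theorem \ref{t2},
\begin{equation}\label{square}
\int_\T\bigl(|S|^2-|S_0|^2\bigr)^2+\int_\T|S^2-S_0^2|^2
\ll N^{7/3+\epsilon}+\int_\fm|S|^4\ll N^{19/8+\epsilon}.
\end{equation}

Let $1\leq|k|\leq N$. Since $I(\beta)\ll\|\beta\|^{-1}$, extending each arc to the whole circle gives
\[
\int_\T|S_0(\alpha)|^2e(-k\alpha)\,d\alpha
=\sum_{q\leq N^{1/3}}\frac{\mu(q)^2}{\phi(q)^2}c_q(k)\bigl(N-|k|+O(qN^{2/3})\bigr).
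\]
We have $|c_q(k)|\leq(q,k)$. Sorting $q$ by the value of $(q,k)$ shows that
\[
\sum_{q\leq N^{1/3}}\frac{q\,(q,k)}{\phi(q)^2}\ll N^\epsilon,\qquad
\sum_{q>N^{1/3}}\frac{(q,k)}{\phi(q)^2}\ll N^{-1/3+\epsilon}.
\]
Hence the $k$th Fourier coefficient of $|S_0|^2$ is $\fS(k)(N-|k|)+O(N^{2/3+\epsilon})$. In the same way, the $n$th coefficient of $S_0^2$ is $\fS(n)n+O(N^{2/3+\epsilon})$ for $1\leq n\leq N$. The squares of these errors sum to $O(N^{7/3+\epsilon})$. Bessel's inequality and \eqref{square} now give Theorem \ref{t1} and Corollary \ref{c1}.

For Corollary \ref{c2}, we have
\[
\int_\T|S^3-S_0^3|\ll N^{5/3+\epsilon}+\Bigl(\int_\T|S|^2\int_\fm|S|^4\Bigr)^{1/2}\ll N^{27/16+\epsilon}
\]
and
\[
\int_\T S_0(\alpha)^3e(-N\alpha)\,d\alpha
=\sum_{q\leq N^{1/3}}\frac{\mu(q)}{\phi(q)^3}c_q(N)\Bigl(\frac{N^2}{2}+O(q^2N^{4/3})\Bigr).
\]
As $|c_q(N)|\leq\phi(q)$, the last sum differs from the asserted main term by $O(N^{5/3})$.

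Finally, \eqref{pointwise} bounds $\sum_{n\leq N}\mu(n)e(n\alpha)$ by $O(N^{2/3+\epsilon})$ on $\fM$. Its fourth moment over $\fM$ is therefore $O(N^{7/3+\epsilon})$. Theorem \ref{t2} and Parseval's identity give Corollary \ref{c3}.

\section{Proof of Theorem \ref{t2}}

We deduce Theorem \ref{t2} from Theorem \ref{t3} and a mean square estimate of a standard type.

\begin{lemma}\label{l1}
Assume GRH. Let $1\leq h\leq X$, and put
\[
f_h(n)=f(n)-\vartheta\frac{h}{\phi(h)}\one_{(n,h)=1}.
\]
For every $\delta>0$,
\[
\int_{\cB(h,\delta)}\Bigl|\sum_{n\sim X}f_h(n)e(n\alpha)\Bigr|^2d\alpha\ll\delta X^{1+\epsilon}.
\]
\end{lemma}

\begin{proof}
We may suppose that $\delta\leq1/2$. Put $\xi=\delta/h$ and write $\alpha=a/h+\beta$ with $|\beta|\leq\xi$. Sum over $a$ modulo $h$, sort the residue classes of $n$ by $g=(n,h)$, and use the orthogonality of characters. The integral becomes
\begin{equation}\label{characters}
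\sum_{g\mid h}\frac{h}{\phi(h/g)}\sum_{\chi\bmod h/g}\int_{-\xi}^{\xi}\Bigl|\sum_nb_ne(n\beta)\Bigr|^2d\beta,
\end{equation}
where $b_n=f_h(n)\chi(n/g)$ if $n\sim X$ and $g\mid n$, and $b_n=0$ otherwise. We claim that
\begin{equation}\label{twists}
\sum_{n\leq x}b_nn^{-it}\ll X^\epsilon(X/g)^{1/2}\qquad(x\leq X,\ |t|\leq X^4).
\end{equation}
If $f=\Lambda$ and $g>1$, the sum has at most one nonzero term. If $f=\Lambda$ and $g=1$, the relevant Dirichlet series is
\[
-\frac{L'}{L}(s,\chi)-\frac{h}{\phi(h)}L(s,\chi),
\]
which has no pole at $s=1$. If $f=\mu$, the series in the variable $n/g$ is $\mu(g)/L(s,\chi')$, where $\chi'$ is the character modulo $h$ induced by $\chi$. Under GRH these series are holomorphic and $O((h(2+|\Im s|))^\epsilon)$ for $\Re s\geq1/2+\epsilon$; see \cite[Section 5.7]{IK}. Perron's formula gives \eqref{twists}.

It follows that each integral in \eqref{characters} is $O(\xi X^{1+\epsilon}/g)$. For $\xi\leq1/X$ this is partial summation. For $\xi>1/X$ we use the inequality
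\[
\int_{-\xi}^{\xi}\Bigl|\sum_{n\sim X}b_ne(n\beta)\Bigr|^2d\beta
\ll\frac1X\int_{-\infty}^\infty\Bigl|\sum_{n\sim X}b_nn^{-it}\Bigr|^2\min\Bigl(1,\frac{(X\xi)^2}{1+t^2}\Bigr)dt,
\]
valid for arbitrary coefficients and $1/X\leq\xi\leq1$ (see \cite[Lemma 4.1]{PR}, restated in \cite[Lemma 3.1]{KLSW}). Here \eqref{twists} handles $|t|\leq X^4$, and the trivial bound handles the rest. Substitution in \eqref{characters} proves the lemma.
\end{proof}

By a dyadic decomposition, it suffices to prove the bound of Theorem \ref{t2} for
\[
F(\alpha)=\sum_{n\sim X}f(n)e(n\alpha),\qquad X\leq N.
\]
Fix a small $\eta>0$, take $\epsilon$ small in terms of $\eta$, and let $N$ be large. For $\lambda\geq N^{11/16+\eta}$ put
\[
\cE_\lambda=\{\alpha\in\fm:|F(\alpha)|>\lambda\}.
\]
We shall show that
\begin{equation}\label{large}
|\cE_\lambda|\leq N^{19/8+4\eta}\lambda^{-4}.
\end{equation}
We may suppose that $\cE_\lambda$ is nonempty, so that $X\geq N^{2/3}$. Define $Y$ by $\lambda=X^{\eta}(XY)^{1/2}$. Then $Y\geq X^{3/8}$.

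On $\fm$ the main term in \eqref{pointwise} is $O(N^{2/3+\epsilon})$, since either $q>N^{1/3}$ or $|\beta|>N^{-2/3}/q$. It follows from \eqref{pointwise} that $\cE_\lambda$ is disjoint from $\fM(X,\min(Y,X^{1/2}))$. Dirichlet's theorem gives $\fM(X,X^{1/2})=\T$. Hence $Y<X^{1/2}$, and $\cE_\lambda$ is disjoint from $\fM(X,Y)$.

For $h\leq X$ and $\alpha\in\fm$,
\[
\frac{h}{\phi(h)}\sum_{\substack{n\sim X\\(n,h)=1}}e(n\alpha)
\ll N^\epsilon\sum_{d\mid h}\min\Bigl(\frac Nd,\frac1{\|d\alpha\|}\Bigr)\ll N^{2/3+\epsilon}.
\]
The sum in Lemma \ref{l1} therefore exceeds $\lambda/2$ in modulus on $\cE_\lambda$. This gives
\[
|\cE_\lambda\cap\cB(h,\delta)|\ll\delta X^{1+\epsilon}\lambda^{-2}=\delta X^{\epsilon-2\eta}/Y,
\]
so $\cE_\lambda$ satisfies \eqref{diffuse}. Also, $|F|^2$ is a trigonometric polynomial of degree at most $N$, so $\cE_\lambda$ is a union of $O(N)=O(X^{3/2})$ intervals.

If $|\cE_\lambda|\geq\sigma$, then $\cE_\lambda\cap[0,x]$ is $(X,Y)$-diffuse for a suitable $x$. Theorem \ref{t3} then gives $\lambda\ll X^\epsilon(XY)^{1/2}$, which is false. Thus $|\cE_\lambda|<X^{3/8}Y^{-2}$, and \eqref{large} follows.

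By Parseval's identity, the points at which $|F|\leq N^{11/16+\eta}$ contribute $O(N^{19/8+2\eta}\log N)$ to $\int_\fm|F|^4$. By \eqref{large}, each of the remaining $O(\log N)$ dyadic ranges of $|F|$ contributes $O(N^{19/8+4\eta})$. Since $\eta$ is arbitrary, Theorem \ref{t2} follows.

\section{Proof of Theorem \ref{t3}}

We begin with two counting lemmas, which will also be used in the proof of Theorem \ref{t4}.

\begin{lemma}\label{l2}
Let $L\geq1$ and $1\leq Y_1\leq Z$. Suppose that $\cA\subseteq\T$ is disjoint from $\fM(Z,Y_1)$ and that $|\cA\cap\cB(h,L/Z)|\leq L/(ZY)$ for $1\leq h\leq L$. Then
\[
\sum_{1\leq h\leq L}|\cA\cap\cB(h,L/Z)|^2\ll\frac{L|\cA|}{ZY}\Bigl(1+\frac{L^2}{Z}+\frac{L}{Y_1}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\alpha\in\cA$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\leq Z/Y_1$ and $|q\alpha-a|\leq Y_1/Z\leq1/q$. Necessarily $q>Y_1$. Among any $q$ consecutive integers $h$, there are $O(1+qL/Z)$ with $\|h\alpha\|\leq L/Z$. So the number of $h\leq L$ for which $\alpha\in\cB(h,L/Z)$ is
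\[
\ll(1+L/q)(1+qL/Z)\ll1+L^2/Z+L/Y_1.
\]
Integrate this over $\cA$, and use the hypothesis for the other factor in each square.
\end{proof}

An integer vector is \emph{primitive} if its coordinates have no common factor.

\begin{lemma}\label{l3}
Let $\alpha,\alpha'$ be real, $H\geq1$ and $1\leq L<Z/2$. Let $\cV$ be the set of primitive vectors $(k,k',j)\in\Z^3$ with
\[
H/4<k,k'\leq H,\qquad|k\alpha-k'\alpha'-j|\leq2H/Z.
\]
Let $W$ be the number of $h$ with $1\leq h\leq L$ and $\alpha,\alpha'\in\cB(h,L/Z)$. Then
\begin{equation}\label{lattice1}
\#\cV\ll1+\frac{H^3}{Z}+\frac{H^2}{L}(1+W).
\end{equation}
If $L=12(HZ)^{1/2}$, then also
\begin{equation}\label{lattice2}
\#\cV\ll\Bigl(1+\frac{H^2}{L}\Bigr)W.
\end{equation}
\end{lemma}

\begin{proof}
For $v=(k,k',j)$ put $\Delta=k\alpha-k'\alpha'-j$. For a primitive vector $u=(h,a,a')$ put
\[
\theta=h\alpha-a,\qquad\theta'=h\alpha'-a',\qquad\ell(u)=\max(|h|,Z|\theta|,Z|\theta'|).
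\]
Say that $u$ is \emph{normal} to $v$ if $ka-k'a'=jh$, or equivalently if $k\theta-k'\theta'=h\Delta$.

We first show that a given $u$ is normal to $O(1+H^2/\ell(u))$ elements of $\cV$. Two distinct such elements $v_1,v_2$ are linearly independent, so $v_1\times v_2=t(a,-a',-h)$ for a nonzero integer $t$. Consequently
\[
|k_1k_2'-k_2k_1'|=|th|,\qquad|k_1\Delta_2-k_2\Delta_1|=|t\theta'|,\qquad|k_1'\Delta_2-k_2'\Delta_1|=|t\theta|.
\]
The quantities $k'/k$, $Z\Delta/k$ and $Z\Delta/k'$ are bounded on $\cV$. One of them, depending only on $u$, takes values at least $\ell(u)/H^2$ apart at any two elements normal to $u$. This proves the assertion.

If $\ell(u)\leq L$, then $h\neq0$, and we choose the sign of $u$ so that $h>0$. Each multiple $tu$ with $1\leq t\leq L/\ell(u)$ has its first coordinate counted by $W$. Since $L/Z<1/2$, that coordinate determines $tu$, and hence $t$ and $u$. Therefore
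\begin{equation}\label{normals}
\sum_{\substack{\ell(u)\leq L\\h>0}}\frac1{\ell(u)}\leq\frac{2W}{L}.
\end{equation}

We now prove \eqref{lattice1}. The set $\cV$ lies in a symmetric convex body of volume $16H^3/Z$. If $\cV$ spans $\mathbb{R}^3$, we use Blichfeldt's inequality \cite{Bl}: a convex body in $\mathbb{R}^3$ of volume $V$, whose integer points are not coplanar, contains at most $6V+3$ of them. If $\cV$ spans a plane, it has a common normal $u$. The bound $O(1+H^2/\ell(u))$ then suffices, by \eqref{normals} if $\ell(u)\leq L$ and directly if $\ell(u)>L$. In the remaining case $\#\cV\leq1$.

For \eqref{lattice2}, let $v\in\cV$ and $Q=(HZ)^{1/2}$. The pairs $(h,a)$ with $ka\equiv jh\pmod{k'}$ form a lattice of determinant at most $H$. The region $|h|\leq Q$, $|h\alpha-a|\leq Q/Z$ has area $4H$, so by Minkowski's theorem it contains a nonzero point of this lattice. With $a'=(ka-jh)/k'$ we get
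\[
|\theta'|=|k\theta-h\Delta|/k'\leq12Q/Z.
\]
After removing any common factor, we have a normal $u$ to $v$ with $\ell(u)\leq L$. Hence
\[
\#\cV\ll\sum_{\substack{\ell(u)\leq L\\h>0}}\frac{L+H^2}{\ell(u)},
\]
and \eqref{normals} completes the proof.
\end{proof}

Notice that the integral of $W$ over $(\alpha,\alpha')\in\cA^2$ is the sum estimated in Lemma \ref{l2}.

For the rest of this section $\cE$ is $(X,Y)$-diffuse. Call a function $T$ \emph{acceptable} if
\[
\int_\cE|T|\ll X^\epsilon(XY)^{1/2}\sigma,
\qquad\text{or equivalently}\qquad
\Bigl(\int_\cE|T|\Bigr)^2\ll\frac{X^{11/8+\epsilon}\sigma}{Y}.
\]
Let $w(x)=(\sin(\pi x/2)/(\pi x/2))^2$. Then $w\geq0$, and $w\gg1$ on $[-1,1]$. By Poisson summation,
\begin{equation}\label{kernel}
0\leq\sum_{n\in\Z}w(n/R)e(nx)\ll R\,\one_{\|x\|\leq1/R}\qquad(R\geq1).
\end{equation}

\begin{lemma}\label{l4}
Suppose that $X^{1/4}\ll K\ll X^{3/8}$ and $R\ll X/K$. If $|a_k|,|b_l|\leq1$, then
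\[
T(\alpha)=\sum_{k\sim K}\sum_{l\leq R}a_kb_le(kl\alpha)
\]
is acceptable.
\end{lemma}

\begin{proof}
By adding zero coefficients we may suppose that $R\geq X/K$. Write $|T|=\omega T$ with $|\omega|=1$. The Cauchy--Schwarz inequality in $l$ and \eqref{kernel} give
\begin{align*}
\Bigl(\int_\cE|T|\Bigr)^2
&\ll R\sum_{l\in\Z}w(l/R)\Bigl|\sum_{k\sim K}a_k\int_\cE\omega(\alpha)e(kl\alpha)\,d\alpha\Bigr|^2\\
&\ll\frac{X^2}{K^2}\iint_{\cE^2}\#\{(k,k',j):k,k'\sim K,\ |k\alpha-k'\alpha'-j|\leq K/X\}\,d\alpha\,d\alpha'.
\end{align*}
Consider the triples whose greatest common divisor is $g$. After division by $g$ they are counted by Lemma \ref{l3} with $H=K/g$ and $Z=X$. Take $L=12(HX)^{1/2}$. By \eqref{lattice2} and Lemma \ref{l2} with $Y_1=Y$, their contribution to the double integral is
\[
\ll\frac{\sigma}{XY}(L+H^2)\Bigl(H+\frac LY\Bigr).
\]
The range of $K$ and the bound $Y\geq X^{3/8}$ give
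\[
L+H^2\ll KX^{3/8}g^{-1/2},\qquad H+L/Y\ll Kg^{-1/2}.
\]
Summing over $g\leq K$, we obtain $(\int_\cE|T|)^2\ll X^{11/8}\sigma Y^{-1}\log X$.
\end{proof}

The next lemma is where Theorem \ref{t4} is used.

\begin{lemma}\label{l5}
Let $K\leq P$ be positive integers with $PK\geq X^{3/8}$ and $P^4K\ll X$, and let $R\ll X/(PK)$. If $|a_p|,|b_k|,|d_l|\leq1$ and $p$ runs over primes, then
\[
T(\alpha)=\sum_{p\sim P}\sum_{k\sim K}\sum_{l\leq R}a_pb_kd_le(pkl\alpha)
\]
is acceptable.
\end{lemma}

\begin{proof}
Put $H=PK$. We may suppose that $R$ is an integer with $R\geq X/H$. Let
\[
G(\beta)=\sum_{l\leq R}d_le(l\beta),\qquad G_1(\beta)=\sum_{k\sim K}b_kG(k\beta).
\]
Let $G^+$ be the step function equal to the supremum of $|G|$ on each interval $[j/R,(j+1)/R)$. Define $G_1^+$ in the same way, with $M=KR$ in place of $R$. By the large sieve and the divisor bound,
\[
\|G^+\|_2^2\ll R,\qquad\|G_1^+\|_2^2\ll X^{1+\epsilon}/P.
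\]
Put
\[
B=(X/Y)^{1/2},\qquad g=G^+\one_{G^+>B},\qquad g_1=\min(G_1^+,KB).
\]
Since $|G|\leq B+g$, we have $|G_1(\beta)|\leq g_1(\beta)+\sum_{k\sim K}g(k\beta)$. Hence
\begin{equation}\label{split}
|T(\alpha)|\leq\sum_{p\sim P}g_1(p\alpha)+\sum_{p\sim P}\sum_{k\sim K}g(pk\alpha).
\end{equation}

Apply Theorem \ref{t4} to the sets $\cF_t=\{g_1>t\}$, which have measure at most $\min(1,\|G_1^+\|_2^2/t^2)$. This gives
\[
\frac1\sigma\int_\cE\sum_{p\sim P}g_1(p\alpha)\,d\alpha
\ll\int_0^{KB}\Bigl(\frac YK+(PY|\cF_t|)^{1/2}\Bigr)dt\ll X^\epsilon(XY)^{1/2}.
\]
So the first sum in \eqref{split} is acceptable.

For the second sum, let $\tilde g$ be the convolution of $g$ with the Fej\'er kernel of order $R$. This kernel is nonnegative, and it is $\gg R$ when $\|x\|\leq1/(2R)$. Thus $g\ll\tilde g$ pointwise. We use the divisor bound, expand $\tilde g$ in its Fourier series, and apply \eqref{kernel}:
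\begin{align*}
\int_\cE\sum_{p,k}g(pk\alpha)\,d\alpha
&\ll X^\epsilon\int_\cE\sum_{n\in\Z}w(n/H)\tilde g(n\alpha)\,d\alpha\\
&\ll X^\epsilon H\sigma\|g\|_1+X^\epsilon H\|g\|_2\Bigl(\sum_{1\leq h\leq R}|\cE\cap\cB(h,R/X)|^2\Bigr)^{1/2}.
\end{align*}
As $\|g\|_1\ll R/B$, the first term is $O(X^\epsilon(XY)^{1/2}\sigma)$. We have $R\ll X^{5/8}$, so by Lemma \ref{l2} the square of the second term is
\[
\ll X^\epsilon H^2R\cdot\frac{R\sigma}{XY}\Bigl(1+\frac{R^2}{X}+\frac RY\Bigr)\ll\frac{X^{5/4+\epsilon}\sigma}{Y}.
\]
The second sum in \eqref{split} is therefore acceptable too.
\end{proof}

It remains to decompose $f$. Put $z=X^{1/8}$. For $n\leq X$, Heath-Brown's identity (\cite{HB}; see also \cite[Section 13.3]{IK}) states that
\[
f(n)=\sum_{j=1}^8(-1)^{j-1}\binom8j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\m_1,\dots,m_j\leq z}}\mu(m_1)\cdots\mu(m_j)\,\nu(n_1),
\]
where $\nu(n_1)=\log n_1$ if $f=\Lambda$, and $\nu(n_1)=\one_{n_1=1}$ if $f=\mu$. We fix $j$ and divide the tuples with $n\sim X$ into four classes.

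(i) Suppose that some $n_i$ exceeds $X^{3/8}$, and take the least such $i$. With the other variables fixed, $n_i$ runs over an interval. Each $\alpha\in\cE$ has a reduced approximation $|\alpha-a/q|\leq q^{-2}$ with $Y<q\leq X/Y$. By partial summation and \cite[Lemma 2.2]{Va}, this class contributes
\[
\ll X^\epsilon\sum_{d\leq X^{5/8}}\min\Bigl(\frac Xd,\frac1{\|d\alpha\|}\Bigr)\ll X^\epsilon\Bigl(\frac Xq+X^{5/8}+q\Bigr)\ll X^{5/8+\epsilon},
\]
which is acceptable.

(ii) Suppose that (i) does not apply, but that some $n_i$ exceeds $X^{1/4}$. We take the first such variable as the variable $k$ of Lemma \ref{l4}.

In the other cases every $n_i$ is at most $z^2$. We may then write $n_i=p_is_i$ uniquely, where $s_i$ has no prime factor above $z$, and $p_i$ is either $1$ or a prime above $z$. Let $\pi_1\geq\pi_2\geq\cdots$ be the numbers $p_i$ in decreasing order, with ties broken by index and the list continued by ones.

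(iii) Suppose that $\pi_5>1$. Then $\pi_4\pi_5>X^{1/4}$ and $\pi_4^4\pi_5\leq X$. If $\pi_4\pi_5\leq X^{3/8}$, we take $k=\pi_4\pi_5$ in Lemma \ref{l4}. Otherwise we take $p=\pi_4$ and $k=\pi_5$ in Lemma \ref{l5}.

(iv) Suppose that $\pi_5=1$, and put $s=\prod_im_is_i$. Then $\pi_1^4s>X/2$, so $\pi_1s>X^{1/4}/2$. Start with $\pi_1$, and multiply successively by $m_1,\dots,m_j$, then by the prime factors of $s_1$ in nondecreasing order, then by those of $s_2$, and so on. Stop as soon as the product $k$ exceeds $X^{1/4}/2$. Since $\pi_1\leq X^{1/4}$ and each new factor is at most $z$, we have $k\leq X^{3/8}$. We use this $k$ in Lemma \ref{l4}. At most one $s_i$ has been split, say as $s's''$, subject to the condition that the largest prime factor of $s'$ is at most the least prime factor of $s''$.

In (ii)--(iv) we must still separate the variables. There are $O(1)$ choices for the ordering of the $p_i$ and for the variable at which we stop. We expand $\log n_1$ as a sum over the factors of $n_1$, and restrict each variable to a range between consecutive powers of $2$. We keep only the $(\log X)^{O(1)}$ boxes that contain a tuple of the class in question. The conditions linking different variables, including $n\sim X$, are then $O(1)$ inequalities $A\leq B$ or their negations. Here $A$ and $B$ are positive integers, at most $X^2$, and each is a product of functions of single variables.

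Let $\rho$ be the continuous function that equals $1$ on $[-2\log X,0]$, vanishes outside $[-2\log X-1,X^{-2}/2]$, and is linear on the two intervals between. Then
\[
\one_{A\leq B}=\rho(\log(A/B))=\int_{-\infty}^\infty\hat\rho(t)(A/B)^{2\pi it}\,dt,\qquad\|\hat\rho\|_1\ll\log X.
\]
This separates the variables at the cost of a power of $\log X$. On grouping them, we obtain sums of the shapes in Lemmas \ref{l4} and \ref{l5}, with coefficients $O(X^\epsilon)$. All of these are acceptable, which proves Theorem \ref{t3}.

\section{Proof of Theorem \ref{t4}}

We shall show that a failure of the theorem persists when $\cE$ is replaced by a much sparser set $\cA$, made from pairs of related points of $\cE$. Composing two relations in $\cA$ will then produce more solutions than Lemma \ref{l3} allows.

The theorem is trivial if $PK\leq Y$. Since $PK\leq(P^4K)^{2/5}$, we may therefore suppose that
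\begin{equation}\label{ranges}
X^{3/8}\leq Y<PK\ll X^{2/5},\qquad X^{3/16}\leq P\ll X^{5/24},\qquad PK^2\ll X^{3/5}.
\end{equation}
In this section $p$ and $q$, with or without further marks, are primes in $(P/2,P]$. We write $A\lesssim B$ for $A\ll B(\log X)^{O(1)}$. Put
\[
u=|\cF|,\qquad Z=PX,\qquad L=(PX^2)^{1/3},\qquad Y_1=Z/L=(P^2X)^{1/3}.
\]
We may suppose that $u>0$.

\subsection*{Preliminaries}
For a function $g$ on $\T$ define
\[
U_qg(\beta)=\frac1q\sum_{q\alpha=\beta}g(\alpha).
\]
Then $\int_\cF U_q\one_\cE=|\cE\cap q^{-1}\cF|$, and the $n$th Fourier coefficient of $U_qg$ is $\hat g(qn)$. For $q\neq q'$, the map $\gamma\mapsto(q'\gamma,q\gamma)$ is a bijection from the solutions of $qq'\gamma=\beta$ to the pairs $(\alpha,\alpha')$ with $q\alpha=q'\alpha'=\beta$. Hence, for any measurable $\cG\subseteq\T$,
\begin{equation}\label{lift}
\int_\cG U_qg\cdot U_{q'}g=\int_\T g(q\gamma)g(q'\gamma)\one_\cG(qq'\gamma)\,d\gamma.
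\end{equation}

If $\cG$ is a union of at most $X^2$ intervals and $|\cG|\geq1/X$, then
\begin{equation}\label{bessel}
\sum_q\|U_q\one_\cG\|_2^2\ll|\cG|+P|\cG|^2.
\end{equation}
Indeed, the zero frequency contributes at most $P|\cG|^2$, and an integer $n$ with $0<|n|\leq X^6$ is divisible by $O(1)$ of the primes $q$. Larger frequencies are negligible, because $|\hat\one_\cG(n)|\leq X^2/|n|$ and $n$ has $O(\log|n|)$ prime factors. For $\cG=\cE$ the right side of \eqref{bessel} is $O(\sigma)$.

We also have
\begin{equation}\label{pullback}
|q^{-1}\cE\cap\cB(h,\delta)|\leq\delta/Y\qquad(1\leq h\leq X,\ 0<\delta<1/(2P)).
\end{equation}
If $q\mid h$, the set on the left is $q^{-1}(\cE\cap\cB(h/q,\delta))$, and \eqref{diffuse} applies. If $q\nmid h$, multiplication by $q$ is injective on $\cB(h,\delta)$, since $\|hj/q\|\geq1/q>2\delta$ whenever $q\nmid j$. It therefore multiplies the measure of our set by $q$. The image lies in $\cE\cap\cB(h,q\delta)$, and \eqref{diffuse} applies again.

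Now suppose that the left side in Theorem \ref{t4} exceeds $C(Y/K+(PYu)^{1/2})$ for a sufficiently large constant $C$. By the Cauchy--Schwarz inequality and \eqref{bessel}, the primes with $\|U_p\one_\cE\|_2^2>1/(PY)$ contribute to that side at most
\[
\sigma^{-1}(PYu)^{1/2}\sum_p\|U_p\one_\cE\|_2^2\ll(PYu)^{1/2}.
\]
We discard them. From now on all primes belong to the remaining set $\cP$. Put $U=\sum_{q\in\cP}U_q$ and $r=\sigma^{-1}\int_\cF U\one_\cE$. Then
\begin{equation}\label{assume}
r\geq Y/K,\qquad r^2\geq PYu.
\end{equation}

We have $U\one_\cE\leq P$. The points of $\cF$ at which $U\one_\cE<r\sigma/2$ account for at most half of the integral defining $r$. A dyadic decomposition therefore gives $m>0$ and $\cF'\subseteq\cF$ such that $m\leq U\one_\cE<2m$ on $\cF'$, and
\[
r\sigma\lesssim I'\leq r\sigma,\qquad\text{where}\quad I'=\int_{\cF'}U\one_\cE.
\]
In particular, $|\cF'|\leq I'/m$ and $m\gtrsim r\sigma/u$.

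\subsection*{Passing to a sparser set}
Put $\cE_p=\cE\cap p^{-1}\cF'$ and $R=\sum_p\one_{\cE_p}$. Then $\int_\T R=I'$, and
\[
\int_{\cF'}UR=\int_\T R^2\geq I'^2/\sigma.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sigma}
\Sigma:=\sum_p\int_{\cF'}(U\one_{\cE_p})^2\geq\frac{I'^4}{P|\cF'|\sigma^2}\gtrsim\frac{mr^3\sigma}{P}\gtrsim\frac{r^4\sigma^2}{Pu}.
\end{equation}
Thus \eqref{assume} gives $\Sigma\gtrsim Y^3\sigma^2/K^2=X^{3/4}/(YK^2)$.

Expand the square in $\Sigma$ as a sum over $q,q'$. By \eqref{bessel}, the terms with $q=q'$ contribute $O(P\sigma)$. This is $o(\Sigma)$, because \eqref{ranges} gives $PK^2\ll X^{3/5}$ and $X^{3/8}Y\geq X^{3/4}$.

We rewrite the other terms by \eqref{lift}. By \eqref{pullback}, the points $\gamma\in\fM(Z,Y_1)$ contribute in total at most
\[
\frac{P^3Y_1^2}{ZY}=\frac{P^{10/3}}{X^{1/3}Y}.
\]
This too is $o(\Sigma)$, because $P^{10/3}K^2\leq(P^4K)^{16/15}\ll X^{16/15}$ and $16/15<13/12$.

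Divide $\T$ into $\lceil X\rceil$ equal intervals, which we call \emph{cells}. For $q\neq q'$ let
\[
\cA_{q,q'}=\{\gamma\notin\fM(Z,Y_1):q\gamma\in\cE,\ q'\gamma\in\cE,\ qq'\gamma\in\cF'\}.
\]
Let $\cC_{q,q'}$ be the union of the cells that meet $q^{-1}\cF\cap q'^{-1}\cF$, and put
\[
J_{q,q'}=\sum_p|\cA_{q,q'}\cap p^{-1}\cC_{q,q'}|.
\]
If $q\gamma$ and $q'\gamma$ lie in $\cE_p$, then $p\gamma\in\cC_{q,q'}$. We have therefore shown that $\sum_{q\neq q'}J_{q,q'}\gg\Sigma$.

Let $\cF^+$ be the closed neighborhood of $\cF$ of radius $P/X$. Since $M\ll X/P$, we have $|\cF^+|\ll u$. Also $\cC_{q,q'}\subseteq q^{-1}\cF^+\cap q'^{-1}\cF^+$. By \eqref{lift} and \eqref{bessel},
\[
\sum_{q\neq q'}|\cA_{q,q'}|\leq\int_{\cF'}(U\one_\cE)^2\leq2mr\sigma,\qquad
\sum_{q\neq q'}|\cC_{q,q'}|\leq\|U\one_{\cF^+}\|_2^2\ll Pu(1+Pu).
\]
Let $c>0$ be a small constant. The pairs for which
\[
J_{q,q'}\leq\frac{c\,\Sigma\,|\cA_{q,q'}|}{mr\sigma}\qquad\text{or}\qquad
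J_{q,q'}\leq\frac{c\,\Sigma\,|\cC_{q,q'}|}{Pu(1+Pu)}
\]
account for less than half of $\sum_{q\neq q'}J_{q,q'}$. Fix a pair satisfying neither inequality, and drop the subscripts. By \eqref{sigma} and \eqref{assume},
\begin{equation}\label{degrees}
\frac{J}{|\cA|}\gtrsim\frac{r^2}{P}\gg X^{3/20},\qquad
\frac{J}{|\cC|}\gtrsim\frac{r^4\sigma^2}{P^2u^2(1+Pu)}\geq\frac{Y^2\sigma^2}{1+r^2/Y}.
\end{equation}
Define $D=PJ^2/(|\cA||\cC|)$. Since $r\geq Y/K$ and $Y^4\sigma^2=X^{3/4}$, we obtain
\begin{equation}\label{lower}
D\gtrsim Y^2\sigma^2\min(r^2,Y)\geq\frac{X^{3/4}}{\max(K^2,Y)}.
\end{equation}
The choice of $\cP$ and \eqref{lift} also give
\begin{equation}\label{sparse}
|\cA|\leq\|U_q\one_\cE\|_2\|U_{q'}\one_\cE\|_2\leq\frac1{PY}.
\end{equation}

\subsection*{Composing two relations}
We next prove that
\begin{equation}\label{upper}
D^2\lesssim P^{11/3}X^{1/3}/Y.
\end{equation}
Give each cell $\mathcal I\subseteq\cC$ the weight $\sum_p|\cA\cap p^{-1}\mathcal I|$. These weights are at most $P/X$, their sum is $J$, and their mean is $\asymp J/(X|\cC|)$. Call a cell \emph{heavy} if its weight is at least half the mean. The heavy cells have total weight at least $J/2$.

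For $\gamma\in\cA$, let $t(\gamma)$ be the number of $p$ for which $p\gamma$ lies in a heavy cell. Then $\int_\cA t\geq J/2$, which exceeds $2|\cA|$ by \eqref{degrees}. Hence
\[
\int_\cA t(t-1)\gg J^2/|\cA|.
\]
Let $\Omega$ be the sum, over $p_1,p_2,p_1',p_2'$ with $p_1\neq p_2$, of the measure of the set of $(\gamma,\gamma_1,\gamma_2)\in\cA^3$ such that
\begin{equation}\label{path}
\|p_1\gamma-p_1'\gamma_1\|\leq1/X,\qquad\|p_2\gamma-p_2'\gamma_2\|\leq1/X.
\end{equation}
These conditions hold if $p_i\gamma$ and $p_i'\gamma_i$ share a heavy cell for $i=1,2$. Therefore
\begin{equation}\label{omega}
\Omega\gg\frac{J^2}{|\cA|}\Bigl(\frac{J}{X|\cC|}\Bigr)^2=\frac{|\cA|D^2}{Z^2}.
\end{equation}

For an upper bound, fix $\gamma_1,\gamma_2$ and the four primes. The difference $x$ of two solutions $\gamma$ of \eqref{path} satisfies $\|p_1x\|,\|p_2x\|\leq2/X$. So $x$ is within $4/Z$ of a multiple of $1/p_1$ and of a multiple of $1/p_2$. As $p_1\neq p_2$ and $8/Z<P^{-2}$, both multiples are integers. The solutions $\gamma$ thus form a set of measure $O(1/Z)$. This set is empty unless, for some integer $j$,
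\[
|k\gamma_1-k'\gamma_2-j|\leq2P^2/Z,\qquad k=p_2p_1',\quad k'=p_1p_2'.
\]
Each pair $(k,k')$ arises from at most four choices of the primes. Hence
\begin{equation}\label{omega2}
\Omega\ll(\Omega_1+\Omega_2)/Z,
\end{equation}
where $\Omega_1$ and $\Omega_2$ are the integrals over $\cA^2$ of the numbers of primitive and imprimitive triples $(k,k',j)$ of this form.

An imprimitive triple is divisible by a prime in $(P/2,P]$. Dividing by it gives primes $p,p'$ with $\|p\gamma_1-p'\gamma_2\|\leq4/X$. We majorize this condition by the Fej\'er kernel of order $\lfloor X/8\rfloor$. A nonzero integer of size at most $PX$ has $O(1)$ prime factors in $(P/2,P]$, so the Cauchy--Schwarz inequality and Parseval's identity give
\[
\Omega_2\ll\frac PX\sum_{|h|\leq X}\Bigl|\sum_p\hat\one_\cA(ph)\Bigr|^2
\ll\frac PX\bigl(P^2|\cA|^2+P|\cA|\bigr)\ll\frac{P^3|\cA|}{Z}.
\]

For $\Omega_1$ we use \eqref{lattice1} with $H=P^2$. Lemma \ref{l2} applies to $\cA$, by \eqref{pullback} and the exclusion of $\fM(Z,Y_1)$. Since $L^2/Z=L/Y_1=(X/P)^{1/3}$, we find that
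\[
\Omega_1\ll|\cA|^2\Bigl(1+\frac{P^6}{Z}+\frac{P^4}{L}\Bigr)+\frac{P^4|\cA|}{ZY}\Bigl(\frac XP\Bigr)^{1/3}.
\]
By \eqref{sparse} we have $Z|\cA|\leq X/Y$. Also $X/L=(X/P)^{1/3}$. Combining these estimates with \eqref{omega} and \eqref{omega2} gives
\[
YD^2\ll X+P^5+P^3Y+P^{11/3}X^{1/3}.
\]
The last term dominates in the range \eqref{ranges}. This proves \eqref{upper}.

\subsection*{Conclusion}
From \eqref{lower} and \eqref{upper},
\[
X^{7/6}Y\lesssim P^{11/3}\max(K^4,Y^2).
\]
If $K^2\geq Y$, then $K\leq P$ and \eqref{ranges} give
\[
X^{37/24}\leq X^{7/6}Y\lesssim P^{11/3}K^4\leq(PK)^{23/6}\ll X^{23/15}.
\]
This is impossible for large $X$, because $37/24-23/15=1/120$. If $K^2<Y$, then
\[
X^{7/6}\lesssim P^{11/3}Y\leq P^{2/3}\cdot P^4K\ll X^{41/36},
\]
which is also impossible. This completes the proof of Theorem \ref{t4}, and with it the proofs of Theorems \ref{t1}--\ref{t3}.

\end{document}
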